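\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{{\sf OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\preserver}{\textsc{Pairwise Distance Preserver}\xspace}
\newcommand{\pairwise}{\textsc{Pairwise Spanner}\xspace}
\newcommand{\DSF}{\textsc{Directed Steiner Forest}\xspace}

\title{Approximating Pairwise Spanners without Junction Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit [SODA '17] gave an $O(n^{3/5+\eps})$-approximation for the sparsest subgraph that meets a given distance bound for each of a given set of vertex pairs. This problem includes distance preservers and Directed Steiner Forest with uniform costs. Their proof combines several algorithms, and its hardest part is a distance-constrained version of the junction tree method.

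We give a short, self-contained proof of their theorem. The algorithm samples edges according to the standard flow LP, and then joins the terminals to random vertices by paths that use few additional edges. The analysis needs only two union bounds and an induction along a path. It also yields the better ratio $O(\sqrt n\log^{5/2}n)$, which improves on the $O(n^{4/7+\eps})$ known for Directed Steiner Forest with uniform costs as well.
\end{abstract}

\section{Introduction}

A \emph{spanner} retains few edges of a graph while keeping its distances approximately intact. Besides asking how sparse spanners are in the worst case, one can ask for the sparsest spanner of a given graph. When all pairs of vertices must be served, Berman et al.~\cite{BBMRY13} achieve a ratio of $\tO(\sqrt n)$, even in directed graphs. Their algorithm rounds an LP and adds shortest-path trees at about $\sqrt n$ random roots. The trees are affordable because any spanner of a connected graph has at least $n-1$ edges.

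When only prescribed pairs must be served, the optimum may be far smaller than $n$, and this accounting fails. Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit~\cite{CDKL20} nevertheless obtained a ratio of $O(n^{3/5+\eps})$. They guess the optimum, use the algorithm of~\cite{BBMRY13} if it is large, and otherwise cover the pairs greedily, with one procedure for short paths and another for long paths. The second procedure searches for a \emph{junction tree} of low density. It layers the graph, applies height reduction~\cite{Z97,CEGS11}, solves a second LP, prunes and buckets the solution, and finally calls the Group Steiner Tree rounding of~\cite{GKR00}.

In this paper we show that one rounding procedure handles every instance. We use no junction trees, no greedy covering and no guess of the optimum. The only outside tools are polynomial-time linear programming and shortest-path computations.

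\subsection{Our Results and Techniques}

Except in Section~\ref{sec:lengths}, graphs are unweighted. We write $d_G$ for distance in $G$, $n$ for the number of vertices, and $\opt$ for the size of an optimal solution.

\begin{definition}
An instance of \pairwise consists of a directed or undirected graph $G=(V,E)$, a set of pairs $P\subseteq V\times V$, and an integer $D(s,t)\ge d_G(s,t)$ for each $(s,t)\in P$. The task is to choose as few edges as possible so that they contain, for each $(s,t)\in P$, an $s$--$t$ path of length at most $D(s,t)$.
\end{definition}

The choice $D=d_G$ gives \preserver, and the choice $D=n-1$ gives \DSF with uniform costs. The following theorem therefore implies all three approximation theorems of~\cite{CDKL20}. (That paper also proves a separate hardness result for additive spanners, which we do not revisit.)

\begin{theorem}\label{thm:main}
\pairwise has an $O(\sqrt n\log^{5/2}n)$-approximation algorithm that runs in expected polynomial time. In particular, it has an $O(n^{3/5+\eps})$-approximation for every $\eps>0$.
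\end{theorem}

As in~\cite{CDKL20}, the algorithm repeats a random experiment until it succeeds. Our guarantee holds against the flow LP, so it also bounds the integrality gap.

The idea is to make the random roots cheaper. First we sample a set $H$ of edges from the LP solution, scaled up by about $\sqrt n$. Then we join each root only to the terminals, and only by paths with at most $L$ edges outside $H$. There are at most $2\,\opt$ terminals, so a root costs $O(L\cdot\opt)$, however long these paths are. We prove that a pair not satisfied by $H$ has, for some $L$, about $L\sqrt n$ roots that would satisfy it (ignoring logarithmic factors). Hence about $\sqrt n/L$ random roots suffice at scale $L$. The two factors of $L$ cancel, and this is why long paths need no separate treatment.

The same algorithm works for preservers when the edges have lengths.

\begin{theorem}\label{thm:lengths}
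The guarantee of Theorem~\ref{thm:main} holds for \preserver with arbitrary nonnegative edge lengths.
\end{theorem}

\subsection{Related Work}

To our knowledge, the ratio of~\cite{CDKL20} for \pairwise had not been improved. Later work carried its junction tree method over to online and weighted problems~\cite{GLQ21,GKL23}. For \DSF with uniform costs, Abboud and Bodwin~\cite{AB18} reached $O(n^{4/7+\eps})$ by combining it with extremal bounds for reachability preservers; see~\cite{CJ26} for a recent overview. We do not improve the $O(n^{2/3+\eps})$ ratio of~\cite{BBMRY13} for general costs.

Several of our ingredients are borrowed. The LP is that of Dinitz and Krauthgamer~\cite{DK11}, and sampling roots to hit the vertices useful to a pair appears in~\cite{BGJRW12,DK11,BBMRY13}. Claim~\ref{clm:sample} is a variant of the antispanner counting argument of~\cite{BBMRY13}, and is close in spirit to the sampling lemma of Karger, Klein and Tarjan~\cite{KKT95}. Joining roots to terminals by cheap paths comes from Feldman, Kortsarz and Nutov~\cite{FKN12} and from Algorithm~2 of~\cite{CDKL20}, which also charges the terminals to $\opt$. Balancing the number of sampled vertices against a budget of missing edges is familiar from additive spanners~\cite{Woodruff10,Chechik13}. Finally, putting a price on a constrained resource is the classical Lagrangian approach to constrained shortest paths~\cite{HZ80}. The parts we believe to be new are Lemmas~\ref{lem:potentials} and~\ref{lem:local}.

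\section{An $\tO(\sqrt n)$-approximation for \pairwise}\label{sec:main}

This section proves Theorem~\ref{thm:main}, apart from one lemma that is proved in Section~\ref{sec:potentials}. We may assume that $G$ is directed: replacing each undirected edge by two opposite arcs at most doubles the optimum, and forgetting directions does not enlarge a solution. We may also assume that $n\ge4$, and that $s\ne t$ and $D(s,t)\le n-1$ for all $(s,t)\in P$. Let $T$ be the set of \emph{terminals}, the vertices that occur in some pair. An $s$--$t$ path of length at most $D(s,t)$ is \emph{feasible}, and $\mathcal P_{s,t}$ is the set of these paths. An edge set \emph{satisfies} $(s,t)$ if it contains one of them.

We use the following relaxation, whose value we denote by $\LP$.
\begin{align*}
\min\quad&\textstyle\sum_{e\in E}x_e\\
\text{s.t.}\quad&\textstyle\sum_{\pi\in\mathcal P_{s,t}}f_\pi=1&&\forall (s,t)\in P\\
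&\textstyle\sum_{\pi\in\mathcal P_{s,t}:\,e\in\pi}f_\pi\le x_e&&\forall (s,t)\in P,\ e\in E\\
&x,f\ge0
\end{align*}
To solve it in polynomial time, route the flow of $(s,t)$ in the layered graph on $V\times\{0,\dots,D(s,t)\}$, from $(s,0)$ to the copies of $t$, with at most $x_e$ units in total on the copies of $e$. Such a flow decomposes into walks, and deleting their cycles leaves feasible paths.

Fix an optimal solution $(x,f)$ and write $x(F)=\sum_{e\in F}x_e$. Clearly $\LP\le\opt$. The edges incident to any terminal have total $x$-value at least $1$, so $|T|\le2\,\LP$.

Given $H\subseteq E$, call the edges outside $H$ \emph{missing}. Let $d_j(u,v)$ be the length of a shortest $u$--$v$ path with at most $j$ missing edges, or $n$ if there is no such path. This path can be found by breadth-first search on $V\times\{0,\dots,j\}$. Our parameters are
\[
h=\lfloor\log_2n\rfloor+1,\qquad \alpha=\sqrt{nh^5},\qquad \beta=96\sqrt{h/n},\qquad L_a=2h(2^a-1)\quad(0\le a\le h).
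\]
Note that $e^h>2^h>n$, $L_0=0$ and $L_h\ge n$.

\paragraph{Algorithm 1}
\begin{itemize}
\item Put each edge $e$ into $H$ independently with probability $\min\{1,\alpha x_e\}$.
\item For $a=1,\dots,h$, put each vertex into $X_a$ independently with probability $\min\{1,\beta/2^a\}$.
\item For every $a$, every root $r\in X_a$ and every terminal $z$, take a path attaining $d_{L_a}(z,r)$ and a path attaining $d_{L_a}(r,z)$, whenever they exist. Output the union of $H$ and these paths.
\end{itemize}

\begin{lemma}\label{lem:cost}
The expected number of edges in the output is at most $769\,\alpha\cdot\LP$.
\end{lemma}
\begin{proof}
A root in $X_a$ adds at most $2|T|L_a\le 8h2^a\,\LP$ edges to $H$. The expected total is thus at most
\[
\alpha\,\LP+\sum_{a=1}^h\frac{\beta n}{2^a}\cdot8h2^a\,\LP=(\alpha+8h^2\beta n)\,\LP=769\,\alpha\cdot\LP.\qedhere
\]
\end{proof}

To prove feasibility we need one property of $H$. A \emph{potential} is a function $\phi:V\to\mathbb R$, and an edge $(u,v)$ \emph{violates} it if $\phi(v)>\phi(u)+1$. We say that $H$ \emph{respects} $\phi$ if no edge of $H$ violates it. Let $F(U,\phi)$ be the set of edges that violate $\phi$ and have both ends in $U$. Call $H$ \emph{good} if
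\[
x(F(U,\phi))\le 6h|U|/\alpha\qquad\text{for every $U\subseteq V$ and every $\phi$ that $H$ respects.}
\]

\begin{claim}\label{clm:sample}
$H$ is good with probability at least $1-2n^{-4}$.
\end{claim}
\begin{proof}
Let $|U|=k\ge1$, and list $U$ in nondecreasing order of $\phi$. For each $u\in U$, the vertices $v\in U$ with $\phi(v)>\phi(u)+1$ form a suffix of the list, of length less than $k$. The list and these $k$ lengths determine $F(U,\phi)$. So as $\phi$ and $U$ vary with $|U|=k$, at most $n^{2k}$ different sets $F=F(U,\phi)$ arise. If $x(F)>6hk/\alpha$, then $H$ is disjoint from $F$ with probability at most $e^{-\alpha x(F)}\le n^{-6k}$. If $H$ is not good, one of these events occurs, and their total probability is at most $\sum_{k\ge1}n^{-4k}\le2n^{-4}$.
\end{proof}

If no edge of a path from $s$ violates the potential $d_0(s,\cdot)$, then $H$ contains an equally short path with the same ends. The next lemma extends this observation to paths with a few violations.

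\begin{lemma}\label{lem:potentials}
For every $H\subseteq E$, $s\in V$ and integer $m\ge0$, there are $h$ potentials, all respected by $H$, with the following property. If $\pi$ is an $s$--$v$ path and at most $m$ of its edges violate one or more of these potentials, then $d_{2mh}(s,v)\le|\pi|$.
\end{lemma}

Now fix a pair $(s,t)\in P$, and for $0\le a\le h$ define
\[
U_a=\{v\in V: d_{L_a}(s,v)+d_{L_a}(v,t)\le D(s,t)\}.
\]
Since $D(s,t)<n$, both distances are attained by paths when $v\in U_a$. Hence the output satisfies $(s,t)$ as soon as some $X_a$ meets $U_a$. We show that these sets cannot all be small.

\begin{lemma}\label{lem:local}
If $H$ is good and does not satisfy $(s,t)$, then $\displaystyle\sum_{a=1}^h\frac{|U_a|}{2^a}\ge\frac{\alpha}{24h^2}$.
\end{lemma}
\begin{proof}
For each $a\in\{1,\dots,h\}$ take $m=2^{a-1}-1$, so that $2mh=L_{a-1}$. Apply Lemma~\ref{lem:potentials} with this $m$ to $s$ in $G$, and to $t$ in the reverse of $G$. Negate the potentials from the second application; an edge violates $-\phi$ exactly when its reverse violates $\phi$. This gives $2h$ potentials that $H$ respects. Let $F_a$ be the union of $F(U_a,\phi)$ over these potentials. As $H$ is good,
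\[
x(F_a)\le12h^2|U_a|/\alpha.
\]

Consider any $\pi\in\mathcal P_{s,t}$. All its vertices lie in $U_h$, because $L_h\ge n$. On the other hand $U_0$ is empty, because $H$ does not satisfy $(s,t)$. So for some $a\ge1$, the path lies within $U_a$ but has a vertex $v\notin U_{a-1}$. Split $\pi$ at $v$ into a prefix $\pi_1$ and a suffix $\pi_2$. Since $|\pi_1|+|\pi_2|\le D(s,t)$, we have
\[
d_{L_{a-1}}(s,v)>|\pi_1|\qquad\text{or}\qquad d_{L_{a-1}}(v,t)>|\pi_2|.
\]
By Lemma~\ref{lem:potentials}, the corresponding part of $\pi$ has at least $2^{a-1}$ edges that violate one of the potentials defining $F_a$. These edges have both ends in $U_a$, so they belong to $F_a$.

Thus every $\pi\in\mathcal P_{s,t}$ has $\sum_{a=1}^h|\pi\cap F_a|/2^{a-1}\ge1$. Averaging with the weights $f_\pi$ and using the LP constraints,
\[
1\le\sum_{a=1}^h\frac{x(F_a)}{2^{a-1}}\le\frac{24h^2}{\alpha}\sum_{a=1}^h\frac{|U_a|}{2^a}.\qedhere
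\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on a good $H$, and consider a pair that it does not satisfy. The sets $X_a$ are independent of $H$. By Lemma~\ref{lem:local}, the probability that no $X_a$ meets $U_a$ is at most
\[
\exp\Bigl(-\beta\sum_{a=1}^h\frac{|U_a|}{2^a}\Bigr)\le\exp\Bigl(-\frac{\alpha\beta}{24h^2}\Bigr)=e^{-4h}\le n^{-4}.
\]
There are at most $n^2$ pairs, so by Claim~\ref{clm:sample} the output is infeasible with probability at most $2n^{-4}+n^{-2}<1/4$. By Lemma~\ref{lem:cost} and Markov's inequality, it has more than $4\cdot769\,\alpha\cdot\LP$ edges with probability at most $1/4$. Both failures can be detected, and we rerun Algorithm~1 until neither occurs. This takes at most two runs in expectation, and the result has $O(\alpha\cdot\LP)=O(\sqrt n\log^{5/2}n)\cdot\opt$ edges.
\end{proof}

\section{Potentials for Paths with Few Missing Edges}\label{sec:potentials}

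It remains to prove Lemma~\ref{lem:potentials}. We try to keep pace with $\pi$, spending one missing edge at each violation. The $i$th potential allows $2m$ further missing edges and charges about $2^i/m$ for each. If it ever prefers to use the whole allowance, then the length saved doubles our lead over $\pi$. The lead cannot exceed $n$, so this happens fewer than $h$ times.

\begin{proof}[Proof of Lemma~\ref{lem:potentials}]
Write $d_j(v)$ for $d_j(s,v)$; this is nonincreasing in $j$. Appending an edge to a path, and deleting a cycle if one appears, shows that
\begin{align}
d_j(v)&\le d_j(u)+1&&\text{for }(u,v)\in H,\label{eq:free}\\
d_{j+1}(v)&\le d_j(u)+1&&\text{for }(u,v)\in E.\label{eq:paid}
\end{align}
(Both are trivial when $d_j(u)=n$.) For $i=0,\dots,h-1$ define
\[
\lambda_i=\frac{2^i}{m+1},\qquad \phi_i(v)=\min_{0\le j\le2m}\bigl(d_{2mi+j}(v)+j\lambda_i\bigr).
\]
By~\eqref{eq:free}, $H$ respects every $\phi_i$.

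Let $\pi=(v_0,\dots,v_q)$ be a path as in the lemma, with $v_0=s$. For an integer $i\ge0$, say that $v_p$ is \emph{$i$-ahead} if
\[
d_{2mi}(v_p)\le p+1-2^i.
\]
The vertex $v_0$ is $0$-ahead. If $v_p$ is $i$-ahead then $2^i\le p+1\le n$, so $i<h$. Let $i$ be the largest integer for which some vertex of $\pi$ is $i$-ahead, and let $v_p$ be such a vertex. For $p\le r\le q$, let $b_r\le m$ be the number of edges of $\pi$ between $v_p$ and $v_r$ that violate $\phi_i$. We prove by induction on $r$ that
\begin{equation}\label{eq:invariant}
\phi_i(v_r)\le r+1-2^i+b_r\lambda_i.
\end{equation}

For $r=p$, take $j=0$ in the definition of $\phi_i$. The step from $r$ to $r+1$ is immediate if $(v_r,v_{r+1})$ does not violate $\phi_i$. Suppose that it does, so that $b_r=b_{r+1}-1\le m-1$, and let $j$ attain the minimum in $\phi_i(v_r)$. If $j=2m$, then~\eqref{eq:invariant} gives
\[
d_{2m(i+1)}(v_r)=\phi_i(v_r)-2m\lambda_i\le r+1-2^i-(m+1)\lambda_i=r+1-2^{i+1}.
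\]
Then $v_r$ would be $(i+1)$-ahead, contrary to the choice of $i$. Hence $j<2m$, and by~\eqref{eq:paid},
\[
\phi_i(v_{r+1})\le d_{2mi+j+1}(v_{r+1})+(j+1)\lambda_i\le\phi_i(v_r)+1+\lambda_i.
\]
This completes the induction.

Finally, every budget $2mi+j$ in the definition of $\phi_i$ is at most $2mh$, so
\[
d_{2mh}(v_q)\le\phi_i(v_q)\le q+1-2^i+m\lambda_i<q+1.
\]
The left side is an integer, and is therefore at most $q$.
\end{proof}

\section{Distance Preservers with Edge Lengths}\label{sec:lengths}

For Theorem~\ref{thm:lengths}, let the edges have nonnegative lengths $\ell$, and let the feasible paths be the shortest paths. Here two potentials take the place of Lemma~\ref{lem:potentials}.

\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
The feasible paths for $(s,t)$ are exactly the $s$--$t$ paths in
\[
E^{s,t}=\{(u,v)\in E: d_G(s,u)+\ell(u,v)+d_G(v,t)=d_G(s,t)\},
\]
so the relaxation is an ordinary flow LP. Let $c(u,v)$ be the least number of missing edges on a shortest $u$--$v$ path. It is computed by Dijkstra's algorithm, breaking ties by the number of missing edges. In the last step of Algorithm~1, take paths attaining $c(z,r)$ and $c(r,z)$, each provided that it has at most $L_a$ missing edges. Lemma~\ref{lem:cost} is unaffected. For a pair $(s,t)$, put
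\[
U_a=\{v: d_G(s,v)+d_G(v,t)=d_G(s,t),\ c(s,v)\le L_a,\ c(v,t)\le L_a\}.
\]
As before, the pair is satisfied if some $X_a$ meets $U_a$.

The proof of Claim~\ref{clm:sample} applies to any fixed subgraph of $G$. So with probability at least $1-2n^{-2}$, for every pair $(s,t)$ the set $H\cap E^{s,t}$ is good in the graph $(V,E^{s,t})$. Assume this, fix a pair that $H$ does not satisfy, and work in that graph.

Along an edge, $c(s,\cdot)$ increases by at most $1$, and it does not increase along an edge of $H$. The edges where it increases are exactly those that violate the potential $2c(s,\cdot)$. The same statements hold for $-c(\cdot,t)$ and the potential $-2c(\cdot,t)$. (Set the potentials to $0$ where they are undefined.) Let $F_a$ consist of the edges within $U_a$ that violate one of these two potentials. Then $x(F_a)\le12h|U_a|/\alpha$.

Every feasible path lies within some $U_a$ with $a\ge1$ while having a vertex $v\notin U_{a-1}$. One of $c(s,v)$ and $c(v,t)$ then exceeds $L_{a-1}\ge2^{a-1}-1$, so the path has at least $2^{a-1}$ edges in $F_a$. Averaging gives the inequality of Lemma~\ref{lem:local}. The output is therefore infeasible with probability at most $3n^{-2}<1/4$, and we finish as in the proof of Theorem~\ref{thm:main}.
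\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB18}
A.~Abboud and G.~Bodwin.
Reachability preservers: New extremal bounds and approximation algorithms.
In \emph{SODA}, 2018. Full version: arXiv:1710.11250.

\bibitem{BBMRY13}
P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova, and G.~Yaroslavtsev.
Approximation algorithms for spanner problems and Directed Steiner Forest.
\emph{Information and Computation}, 222, 2013.

\bibitem{BGJRW12}
A.~Bhattacharyya, E.~Grigorescu, K.~Jung, S.~Raskhodnikova, and D.~P. Woodruff.
Transitive-closure spanners.
\emph{SIAM Journal on Computing}, 41(6), 2012.

\bibitem{Chechik13}
S.~Chechik.
New additive spanners.
In \emph{SODA}, 2013.

\bibitem{CEGS11}
C.~Chekuri, G.~Even, A.~Gupta, and D.~Segev.
Set connectivity problems in undirected graphs and the directed Steiner network problem.
\emph{ACM Transactions on Algorithms}, 7(2), 2011.

\bibitem{CJ26}
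C.~Chekuri and R.~Jain.
Length-constrained network design in planar digraphs.
In \emph{APPROX/RANDOM}, 2026. arXiv:2607.25811.

\bibitem{CDKL20}
E.~Chlamt\'a\v{c}, M.~Dinitz, G.~Kortsarz, and B.~Laekhanukit.
Approximating spanners and directed Steiner forest: Upper and lower bounds.
\emph{ACM Transactions on Algorithms}, 16(3), 2020. Preliminary version in \emph{SODA} 2017. arXiv:1607.06068.

\bibitem{DK11}
M.~Dinitz and R.~Krauthgamer.
Directed spanners via flow-based linear programs.
In \emph{STOC}, 2011.

\bibitem{FKN12}
M.~Feldman, G.~Kortsarz, and Z.~Nutov.
Improved approximation algorithms for Directed Steiner Forest.
\emph{Journal of Computer and System Sciences}, 78(1), 2012.

\bibitem{GKR00}
N.~Garg, G.~Konjevod, and R.~Ravi.
A polylogarithmic approximation algorithm for the group Steiner tree problem.
\emph{Journal of Algorithms}, 37(1), 2000.

\bibitem{GKL23}
E.~Grigorescu, N.~Kumar, and Y.-S. Lin.
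Approximation algorithms for directed weighted spanners.
arXiv:2307.02774, 2023.

\bibitem{GLQ21}
E.~Grigorescu, Y.-S. Lin, and K.~Quanrud.
Online directed spanners and Steiner forests.
In \emph{APPROX/RANDOM}, 2021. arXiv:2103.04543.

\bibitem{HZ80}
G.~Y. Handler and I.~Zang.
A dual algorithm for the constrained shortest path problem.
\emph{Networks}, 10(4), 1980.

\bibitem{KKT95}
D.~R. Karger, P.~N. Klein, and R.~E. Tarjan.
A randomized linear-time algorithm to find minimum spanning trees.
\emph{Journal of the ACM}, 42(2), 1995.

\bibitem{Woodruff10}
D.~P. Woodruff.
Additive spanners in nearly quadratic time.
In \emph{ICALP}, 2010.

\bibitem{Z97}
A.~Zelikovsky.
A series of approximation algorithms for the acyclic directed Steiner tree problem.
\emph{Algorithmica}, 18(1), 1997.

\end{thebibliography}

\end{document}
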